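\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\def\IR{{\mathbb R}}
\def\IS{{\mathbb S}}
\def\IK{{\mathbb K}}
\def\IC{{\mathbb C}}
\def\ID{{\mathbb D}}
\def\oD{{\overline{\mathbb D}}}
\def\A{{\cal A}}
\def\E{{\mathsf E}_{\cal A}}
\def\J{{\cal J}}
\def\zbar{{\overline z}}
\def\wbar{{\overline w}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\pf{\noindent{\bf Proof.} }
\def\qed{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\title{Diffeomorphic minimisers of mean distortion and the Ahlfors--Hopf equation.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the mean distortion
\[ \E(f)=\int_\Omega \A(\IK(z,f))\,dz \]
of homeomorphisms from a Jordan domain onto the disk with prescribed boundary values, where $\A$ is smooth, convex, increasing and superlinear. Under a weak upper bound on $\log\log\A'$ we prove that there is a unique minimiser and that it is a smooth diffeomorphism. This establishes the conjecture of Astala, Iwaniec, Martin and Onninen for $\A(t)=t^p$, $p>1$, for $\A(t)=e^{pt}$, and for the usual growth rates between and beyond these. The domain need not be convex. On the disk, the inverse of this minimiser is the only solution of the Ahlfors--Hopf equation with these boundary values and an integrable differential; no further integrability of the distortion is assumed. We also show that the conjecture is false for general convex $\A$, and that our growth condition is sharp up to a logarithmic factor.
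\end{abstract}

\section{Introduction}

Let $\Omega\subset\IC$ be a bounded Jordan domain. A map $f\in W^{1,1}_{loc}(\Omega)$ has finite distortion when its Jacobian $J_f$ is nonnegative and locally integrable, and $Df=0$ almost everywhere on $\{J_f=0\}$; see \cite{AIM,HK}. We write
\[ \mu_f=\frac{f_\zbar}{f_z},\qquad \IK_f=\IK(z,f)=\frac{1+|\mu_f|^2}{1-|\mu_f|^2}, \]
with $\mu_f=0$ where $Df=0$. For a convex increasing $\A:[1,\infty)\to[1,\infty)$ the mean distortion and its dual energy are
\begin{equation}
\E(f)=\int_\Omega\A(\IK_f)\,dz,\qquad \E^*(h)=\int_\ID\A(\IK_h)\,J_h\,dw .
\end{equation}
They agree when $h=f^{-1}$ is a homeomorphism. The following problem goes back to \cite[Conjecture 13.1]{AIMO} and \cite{IMO}; we state it as in \cite{MY1,MY5}.

\begin{conjecture}\label{conj}
If $f_0:\oD\to\oD$ is a homeomorphism of finite distortion and $\E(f_0)<\infty$, then $\E$ has a unique minimiser among such homeomorphisms with the boundary values of $f_0$, and it is a smooth diffeomorphism of $\ID$.
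\end{conjecture}

\subsection{Inner variational equations.}

Inner variation of $f$ and of $h$ leads, formally, to
\begin{equation}\label{inner}
F_\zbar=\partial_z\,\A(\IK_f),\qquad F=\frac{2\A'(\IK_f)\,\overline{\mu_f}}{1-|\mu_f|^2},
\end{equation}
and to the Ahlfors--Hopf equation
\begin{equation}\label{AH}
2\A'(\IK_h)\,h_w\overline{h_\wbar}=\Phi,\qquad \Phi\ \mbox{holomorphic}.
\end{equation}
The factor $2$ is for later convenience. For $\A(t)\approx t^p$, $p>1$, Martin and Yao proved the following \cite{MY1}.

\begin{theorem}\label{old}
Let $h:\ID\to\ID$ have quasisymmetric boundary values and $\E^*(h)<\infty$. If $\IK_h\in L^1(\ID)$, then $h$ is a homeomorphism. If $h$ is also a local minimum and $\IK_h\in L^r_{loc}(\ID)$ for some $r>1$, then it is a diffeomorphism.
\end{theorem}

The strongest later result for the disk that we know of is in \cite{MY5}. For $\A$ of power growth it gives a minimiser $f$, in an enlarged class, which is a diffeomorphism from $\ID$ onto $f(\ID)$. Its inverse might collapse continua, called {\em hairs}, onto points of $\IS=\partial\ID$, so it is left open whether $f(\ID)=\ID$. Uniqueness is proved there when there are no hairs; see also \cite{MY3,Zhu}. For exponential growth, regularity is obtained on the assumption that the minimiser satisfies (\ref{AH}). Between analytically finite Riemann surfaces, where there is no such boundary, the exponential and $L^p$ problems are solved in \cite{MY4,MY6}. For linear growth, the case $\A(t)=t$ is settled in \cite{AIMO}, and Guerra and Tione \cite{GT} prove that orientation-preserving stationary points are $C^1$.

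\subsection{Main results.}

Throughout we assume
\begin{equation}\label{A1}
\A\in C^\infty[1,\infty),\qquad \A''\ge0,\qquad \A'(1)>0,\qquad \lim_{t\to\infty}\A'(t)=\infty .
\end{equation}
Our only other condition is
\begin{equation}\label{A2}
\int^\infty\frac{\A'(t)\,\log\log\A'(t)}{\A(t)^2}\,dt<\infty .
\end{equation}
It holds whenever $\log\log\A'\le \A/\log^2\A$ for large $t$. Examples are $\A(t)\approx t^p$ with $p>1$, $t\log(e+t)$, $e^{\sqrt t}$, $e^{pt}$ and all iterated exponentials.

\begin{theorem}\label{main1}
Assume (\ref{A1}) and (\ref{A2}). Let $f_0:\overline\Omega\to\oD$ be a homeomorphism of finite distortion with $\E(f_0)<\infty$. Among the homeomorphisms $\overline\Omega\to\oD$ of finite distortion which equal $f_0$ on $\partial\Omega$, the energy $\E$ has exactly one minimiser $f$. It is a $C^\infty$ diffeomorphism of $\Omega$ onto $\ID$, and $f$ and $h=f^{-1}$ satisfy (\ref{inner}) and (\ref{AH}).
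\end{theorem}

No convexity or smoothness of $\Omega$ is needed. This differs from the case $\A(t)=t$, in which collapsing does occur for non-convex domains \cite{IO}.

\begin{theorem}\label{main2}
In Theorem \ref{main1} let $\Omega=\ID$. Let $h:\oD\to\oD$ be a continuous map of finite distortion in $W^{1,2}(\ID)$ with $h=f_0^{-1}$ on $\IS$. Then $\E^*(h)\ge\E(f)$. If $h$ solves (\ref{AH}) with $\Phi\in L^1(\ID)$, then $h=f^{-1}$.
\end{theorem}

If $t\A'(t)\le q\A(t)$ for some $q$, then (\ref{A2}) holds, local minima solve (\ref{AH}) by \cite{IMO}, and $|\Phi|\le q\A(\IK_h)J_h$. Quasisymmetric maps have quasiconformal extensions. Thus both hypotheses on $\IK_h$ can be removed from Theorem \ref{old}.

\begin{corollary}
Assume (\ref{A1}) and $t\A'(t)\le q\A(t)$. Let $h:\oD\to\oD$ be continuous and of finite distortion, with quasisymmetric boundary values and $\E^*(h)<\infty$. If $h$ solves (\ref{AH}), in particular if it is a local minimum, then it is a smooth diffeomorphism of $\ID$ and the unique minimiser for its boundary values.
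\end{corollary}

Condition (\ref{A2}) cannot be dropped.

\begin{theorem}\label{main3}
Let $\omega$ be an increasing function with $\omega(x)/x\to\infty$ as $x\to\infty$. There is an $\A$ satisfying (\ref{A1}), $\A'\ge2\A$, and $\log\log\A'\le\omega(\A)$ for large $t$, for which Conjecture \ref{conj} is false. In fact there is a homeomorphism $f_0:\oD\to\oD$ of finite energy such that every homeomorphism of finite energy with the same boundary values has essentially unbounded distortion near $0$.
\end{theorem}

We do not treat bounded $\A'$, and we do not prove that (\ref{A2}) is necessary for each individual $\A$.

We first prescribe finitely many boundary values and impose $\IK_f\le L$, and then remove these restrictions. The approximation by polygons and the length--area method are those of Reich and Strebel \cite{RS}. They were applied to mean distortion in \cite{MY3,MY5,Zhu}. The reduction of (\ref{inner}) to a nonlinear Beltrami equation is from \cite{MY2}, and our interior bound uses Domar's iteration \cite{Do}. The main new step is Lemma \ref{tip}, which says that a hair cannot end inside the disk. The link between collapsing and vertical trajectories is known for the Dirichlet energy \cite{CIKO,IO}, but there hairs can end. The counterexample uses holomorphic functions concentrated on thin sets, an idea from the theory of unique extremality \cite{BLMM}.

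\section{Finitely many boundary conditions.}

\subsection{Trajectories.}

Let $\Phi\not\equiv0$ be holomorphic in a simply connected domain. Off its zeros we use natural coordinates $x+iy=\int\sqrt\Phi\,dw$, and we put $dm=|\Phi|\,dw=dx\,dy$. Lengths are measured in the metric $|\Phi|^{1/2}|dw|$. From a zero of order $k\ge0$ there issue $k+2$ vertical prongs. A {\em vertical path} is made of arcs $x={\rm const}$ and may pass through a zero from one prong to another. We use the following standard facts; see \cite[\S\S14--19, 24]{St}, and \cite{Wo} for trees.

\begin{itemize}
\item[(T1)] A vertical path is simple. Among curves with the same endpoints it minimises both length and $\int|\Im\sqrt\Phi\,dw|$. When continued as far as possible it leaves every compact set in both directions. Up to a null set the domain is a countable union of strips of vertical trajectories, so Fubini's theorem applies to them.
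\item[(T2)] The function $Y(w)=\inf\int_{p}^w|\Im\sqrt\Phi\,dw|$ is the distance from $p$ in the $\IR$-tree of horizontal leaves. In a small natural rectangle it has the form $|y-c|+c'$.
\end{itemize}

Fix a dense sequence of distinct points $z_i\in\partial\Omega$ and put $w_i=f_0(z_i)$. For $n\ge4$ the first $n$ points cut $\partial\Omega$ and $\IS$ into corresponding closed arcs, the {\em sides}. Let ${\cal Q}_n$ be the real $(n-3)$-dimensional space of rational $\Phi$ whose only poles in $\oD$ are simple and among $w_1,\dots,w_n$, with $\Phi\,dw^2$ real along $\IS$. Doubling the disk and using the minimality of closed trajectories in their homotopy classes gives a third fact.

\begin{itemize}
\item[(T3)] If $0\ne\Phi\in{\cal Q}_n$, all but finitely many vertical trajectories join the interiors of two disjoint sides. Each minimises length and $\int|\Im\sqrt\Phi\,dw|$ among the curves joining those two sides. The same holds for horizontal trajectories, with $\Re$ in place of $\Im$.
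\end{itemize}

\subsection{The length--area inequality.}

Suppose that $h=f^{-1}$ and that $\lambda>0$ is a function on $\Omega$ for which
\begin{equation}\label{hopf}
\Phi=2\lambda(h)\,h_w\overline{h_\wbar}
\end{equation}
is holomorphic. Write $\IK_f=\cosh s$ and $F=2\lambda\overline{\mu_f}/(1-|\mu_f|^2)$. Then
\begin{equation}\label{FPhi}
F=-\Phi(f)f_z^2(1-|\mu_f|^2),\qquad |F|=\lambda\sinh s,
\end{equation}
and $h$ carries $dm$ to $|F|\,dz$. We identify functions of $z$ and of $w$ through $h$. If $\Phi\not\equiv0$, then in natural coordinates
\begin{equation}\label{frame}
h_x=ae^{i\theta},\quad h_y=ibe^{i\theta},\qquad a/b=e^s,\quad ab=1/|F|,\quad \arg F=\pi-2\theta .
\end{equation}
Let $e_1=e^{i\theta}$ and $e_2=ie^{i\theta}$. For a map $g$ of finite distortion put $\phi=g\circ h$ and
\[ T=e^{-s}\frac{|Dg\,e_2|^2}{J_g}=\frac{|\phi_y|^2}{J_\phi},\qquad \ell=|\Phi(\phi)|^{1/2}|\phi_y|,\qquad \J=|\Phi(\phi)|J_\phi , \]
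where $\phi$ is differentiated in the natural coordinates and $T=e^{-s}$ if $Dg=0$. Then $\ell^2=T\J$, and $T$ depends on $g$ only through $\mu_g$. With $T'=e^s|Dg\,e_1|^2/J_g$ we have $2\IK_g=e^{-s}T'+e^sT$ and $2\IK_\phi=T+T'$. Hence
\[ \IK_g-\IK_f=(T-1)\sinh s+e^{-s}\frac{2|\mu_g-\mu_f|^2}{(1-|\mu_g|^2)(1-|\mu_f|^2)}, \]
an identity which also holds where $Dg=0$. Therefore
\begin{equation}\label{point}
\lambda(\IK_g-\IK_f)\ge|F|(T-1)+2\lambda e^{-s}|\mu_g-\mu_f|^2,\qquad |F|\,T\le\lambda\IK_g .
\end{equation}

Call an embedding $g:\Omega\to\ID$ of finite distortion {\em $n$-admissible} if, at all but countably many points of each side, it has a limit lying in the corresponding side. We do not require $g$ to be onto.

\begin{lemma}\label{RS}
Let $f:\Omega\to\ID$ be a homeomorphism whose inverse $h$ extends continuously to $\oD$ and takes each side into the corresponding side. Suppose (\ref{hopf}) holds with $\Phi\in{\cal Q}_n$ and $\lambda\IK_f\in L^1(\Omega)$. Let $g$ be $n$-admissible. Assume that $f$ is a $C^1$ diffeomorphism, or that $f$ and $g$ are quasiconformal. Then, for each Borel set $V\subset\ID$ for which the last integral is finite,
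\begin{equation}\label{RSineq}
\int_\Omega\lambda(\IK_g-\IK_f)\ge2\int_\Omega\lambda e^{-s}|\mu_g-\mu_f|^2+\frac12\int_V|\Phi|-\int_{g^{-1}(V)}\lambda\IK_g .
\end{equation}
\end{lemma}

\pf This is clear if $\Phi\equiv0$. Otherwise fix $\zeta\in\partial\Omega$ and let $\varrho(z)=\big(|z-\zeta|\log(R/|z-\zeta|)\big)^{-1}$, with $R$ large. Then $\varrho\in L^2(\Omega)$, and $\varrho$ has infinite integral along every curve ending at $\zeta$. Since $b\le a$,
\[ \int\varrho(h)\,b\,dm\le\Big(\int\varrho(h)^2ab\,dm\Big)^{1/2}m(\ID)^{1/2}<\infty . \]
So for almost every vertical trajectory $\gamma$ the curve $h(\gamma)$ does not end at $\zeta$. Applying this to the vertices and to the exceptional points of $g$, we see that $\phi(\gamma)$ joins the same sides as $\gamma$ for almost every $\gamma$. As $\phi\in W^{1,1}_{loc}$, (T3) gives $\int\ell\,dm\ge m(\ID)$.

Since $\phi$ is injective, $\int_{\phi^{-1}(B)}\J\,dm\le m(B)$ for Borel sets $B$. Use $2\ell\le2T+\J/2$ on $\phi^{-1}(V)$ and $2\ell\le T+\J$ elsewhere. This gives
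\[ \int(T-1)\,dm\ge\tfrac12m(V)-\int_{\phi^{-1}(V)}T\,dm . \]
Now integrate (\ref{point}). \qed

\subsection{Minimisers with bounded distortion.}

Let $1<L\le\infty$. Each $F\in\IC$ determines $\mu$, $s$ and $\lambda$ through
\begin{equation}\label{rel}
F=\frac{2\lambda\overline\mu}{1-|\mu|^2},\quad \frac{1+|\mu|^2}{1-|\mu|^2}=\cosh s\le L,\quad
\begin{cases}\lambda=\A'(\cosh s),&\cosh s<L,\\ \lambda\ge\A'(L),&\cosh s=L.\end{cases}
\end{equation}
Put $G_L(F)=\A(\cosh s)$. Then $\mu$ and $G_L$ are locally Lipschitz functions of $F$. They are smooth where $\cosh s<L$, because $\A'(t)^2(t^2-1)$ has positive derivative on $[1,\infty)$. Also $|\nabla G_L|\le\tanh s$, since $d|F|\ge\lambda\cosh s\,ds$ and $dG_L=\lambda\sinh s\,ds$.

An {\em $L$-solution} is a $C^1$ diffeomorphism $f:\Omega\to\ID$, together with a locally quasiregular (possibly constant) function $F$, such that (\ref{rel}) holds with $\mu=\mu_f$, the function $\Phi$ in (\ref{hopf}) is holomorphic, and
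\begin{equation}\label{Feq}
F_\zbar=\partial_zG_L(F).
\end{equation}

\begin{lemma}\label{exist}
Fix $n\ge4$. For all large $L<\infty$ there is an $L$-solution $f$ with $f(z_i)=w_i$ for $i\le n$ and $\Phi\in{\cal Q}_n$. The quantities $\E(f)$ and $\int_\Omega\lambda\IK_f$ are bounded independently of $L$.
\end{lemma}

\pf Composing a Riemann map with a diffeomorphism of $\oD$ gives a quasiconformal $g_0:\Omega\to\ID$ with $g_0(z_i)=w_i$ for $i\le n$. Say $\IK_{g_0}\le L_0$, and let $L>2L_0$. By compactness and polyconvexity, $\E$ has a minimiser $f$ among the quasiconformal maps with these $n$ values and $\IK_f\le L$. Write the last constraint as $|\mu|\le k$, where $\mu=\mu_f$. Clearly $\E(f)\le\E(g_0)$.

{\em Multipliers.} Normalise quasiconformal maps $\Omega\to\ID$ at $z_1,z_2,z_3$. The positions $\pi(\mu)\in\IR^{n-3}$ of the images of $z_4,\dots,z_n$ depend smoothly on $\mu$ in the unit ball of $L^\infty$. By the Ahlfors--Bers variational formula \cite[Chapter V]{Ah}, each nontrivial linear combination of the components of $\pi'(\mu)$ has the form $\nu\mapsto2\Re\int\Phi(f)f_z^2\nu$ with $0\neq\Phi\in{\cal Q}_n$. The convex set
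\[ \big\{\big(\E'(\mu)(\nu-\mu)+t,\ \pi'(\mu)(\nu-\mu)\big):\|\nu\|_\infty\le k,\ t\ge0\big\}\subset\IR^{n-2} \]
does not have $0$ as an interior point, for otherwise the implicit function theorem would give a better competitor. A supporting hyperplane provides $\alpha\in\{0,1\}$ and $\Phi\in{\cal Q}_n$, not both zero, with
\[ \Re\int_\Omega\Big(\frac{2\alpha\A'(\IK_f)\overline\mu}{(1-|\mu|^2)^2}+\Phi(f)f_z^2\Big)(\nu-\mu)\ge0\qquad(\|\nu\|_\infty\le k). \]
The large bracket therefore vanishes where $|\mu|<k$, and is a nonpositive multiple of $\overline\mu$ where $|\mu|=k$. Thus (\ref{hopf}) holds with $\lambda=\alpha\A'(\IK_f)$ where $\IK_f<L$, and $\lambda\ge\alpha\A'(L)$ elsewhere. By (\ref{FPhi}), $F$ and $\lambda$ are integrable.

If $\alpha=0$, then $\IK_f=L$ and $\lambda>0$ almost everywhere. In either case Lemma \ref{RS} gives $\int\lambda(\IK_f-L_0)\le0$. This rules out $\alpha=0$. It also gives
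\[ \tfrac12\int_{\IK_f\ge2L_0}\lambda\IK_f\le L_0\,\A'(2L_0)\,|\Omega|, \]
and so the bound on $\int\lambda\IK_f$.

{\em The equation.} Let $\varphi\in C_0^\infty(\Omega)$ and $g_\tau=z+\tau\varphi$. Uniformly on $\Omega$,
\[ \IK_{f\circ g_\tau}=\IK_f\circ g_\tau+4\tau\Re\Big(\frac{\overline\mu}{1-|\mu|^2}\circ g_\tau\;\varphi_\zbar\Big)+O(\tau^2). \]
Lemma \ref{RS} gives $\int\lambda(\IK_{f\circ g_\tau}-\IK_f)\ge0$. By (\ref{rel}), $\lambda(t-\IK_f)\le\A(t)-\A(\IK_f)$ for $1\le t\le L$. Take $t=\IK_f\circ g_\tau$ and change variables to obtain
\[ 0\le-2\tau\Re\int\A(\IK_f)\varphi_z+2\tau\Re\int F\varphi_\zbar+o(\tau). \]
This proves (\ref{Feq}) in the sense of distributions.

{\em Regularity.} Locally, $F$ differs by a holomorphic function from the Beurling transform of a bounded function. So $F\in L^2_{loc}$, and locally there is $\Theta\in W^{1,2}$ with $\Theta_z=F$ and $\Theta_\zbar=G_L(\Theta_z)$. The Lipschitz constant of $G_L$ is less than $1$, so the difference quotients of $\Theta$ are uniformly quasiregular. The Caccioppoli inequality gives $\Theta\in W^{2,2}_{loc}$, with quasiregular and hence H\"older continuous partial derivatives. Thus $\mu$ is H\"older continuous and $f$ is a $C^1$ diffeomorphism. Finally $|F_\zbar|\le\frac12(|F_z|+|F_\zbar|)\tanh s$, so $F$ is quasiregular. \qed

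Schauder theory for the equation $\Theta_\zbar=G_L(\Theta_z)$ also gives the following. On an open set where $|F|\le R$, and for $L$ large in terms of $R$, an $L$-solution is smooth, and the derivatives of $F$ satisfy interior bounds independent of $L$.

\section{A scalar equation and interior bounds.}

For an $L$-solution with $\Phi\not\equiv0$ put
\[ u=\log|F|-s,\qquad v=u+2s,\qquad\mbox{so that}\quad a=e^{-u/2},\quad b=e^{-v/2}. \]
Since $e^u=\lambda(1-e^{-2s})/2$, the function $u$ increases strictly with $|F|$. It therefore satisfies the maximum principle. We regard $s$ as a nondecreasing function of $u$; it satisfies $1+2s'\le e^{2s}$. As $\A'\to\infty$, {\em an upper bound for $u$ gives upper bounds for $s$, $\lambda$ and $|F|$ which do not depend on $L$}.

Define increasing functions of $u$ by
\begin{equation}\label{PQ}
dP=e^{-s}dv,\qquad dQ=e^sdu,\qquad P(0)=Q(0)=0;\qquad\mbox{then}\quad 0\le dP\le dQ .
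\end{equation}
Off the zeros of $\Phi$ the functions in (\ref{frame}) are continuous and lie in $W^{1,2}_{loc}$. The identity $(h_x)_y=(h_y)_x$ reads $\theta_x=-a_y/b$, $\theta_y=b_x/a$. That is,
\begin{equation}\label{argF}
d\arg F=P_x\,dy-Q_y\,dx .
\end{equation}
Hence $P_{xx}+Q_{yy}=0$. More precisely, for $\xi\in W^{1,2}$ with compact support off the zeros,
\begin{equation}\label{scalar}
\int(P_x\xi_x+Q_y\xi_y)\,dm=\int(v_1\xi_1+u_2\xi_2)\,dz=0,
\end{equation}
where the subscripts $1,2$ denote derivatives along $e_1,e_2$.

\begin{lemma}\label{interior}
Consider a family of $L$-solutions with bounded energy. Suppose either that $\int_\Omega\lambda$ is bounded, or that $L=\infty$ and (\ref{A2}) holds. Then the functions $F$ are locally uniformly bounded in $\Omega$.
\end{lemma}

\pf We may assume $\Phi\not\equiv0$. Let $l=2^k$ and $S_k=\{l<u\le4l\}$. Suppose that $u(z)\ge2l$ and that $u\le4l$ on a disk $B=B(z,\rho)\Subset\Omega$. Let $\eta\in C_0^\infty(B)$ equal $1$ on $\frac12B$, with $|\nabla\eta|\le4/\rho$, and test (\ref{scalar}) with $\eta^2(v-v(l))_+$. Since $dv/du\ge1$ and $(v-v(l))_+\le3l+2s$, we get
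\[ \int_{\frac12B}|\nabla(u-l)_+|^2\le\int_{S_k}\eta^2(v_1^2+u_2^2)\le\frac{C}{\rho^2}\int_{S_k}(l+s)^2 . \]
By the maximum principle, each circle about $z$ in $B$ contains a point where $(u-l)_+\ge l$. So on each such circle $l$ is at most the mean of $(u-l)_+$ plus the integral of $|\nabla(u-l)_+|$. Integrating over radii between $\rho/4$ and $\rho/2$ gives
\[ \rho<\rho_k:=C_0\big(|S_k|^{1/2}+2^{-k}\|s\|_{L^2(\Omega)}\big), \]
with $C_0$ absolute.

Thus if $u(z)\ge2^{k+1}$ and $\rho_k<{\rm dist}(z,\partial\Omega)$, there is a point within $\rho_k$ of $z$ where $u>2^{k+2}$. We repeat this. Since $u$ is locally bounded above, it follows that
\[ u(z)<2^{k_0+1}\quad\mbox{whenever}\quad\sum_{k\ge k_0}\rho_k<{\rm dist}(z,\partial\Omega). \]
The energy bounds $\|s\|_2$. It remains to see that $\sum|S_k|^{1/2}$ has uniformly small tails.

On $S_k$ we have $\lambda>\exp(2^k)$, which settles the first case. In the second case let $t_k=\inf\{t:\A'(t)\ge\exp(2^k)\}$. Then $\IK_f\ge t_k$ on $S_k$, and
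\[ \Big(\sum_{k\ge k_0}|S_k|^{1/2}\Big)^2\le2\E(f)\sum_{k\ge k_0}\frac1{\A(t_k)} . \]
The last series converges by (\ref{A2}), because
\[ \sum_{k\ge0}\frac1{\A(t_k)}=\int_1^\infty\#\{k\ge0:2^k\le\log\A'(t)\}\,\frac{\A'(t)}{\A(t)^2}\,dt . \]
\qed

\section{Limits of solutions; hairs have no tips.}\label{limits}

In this section $f_j$ are $L_j$-solutions, where $L_j\to\infty$ and $L_j=\infty$ is allowed. We assume that
\begin{itemize}
\item the inverses $h_j$ extend continuously to $\oD$, with $h_j(w_i)=z_i$ for $i\le3$;
\item $\E(f_j)$ is bounded, and $F_j$ and $\Phi_j$ are locally uniformly bounded.
\end{itemize}
The Dirichlet integrals $\int|Dh_j|^2=2\int\IK_{f_j}$ are bounded. By the Courant--Lebesgue lemma and the three point condition, the $h_j$ are equicontinuous on $\oD$. We pass to a subsequence such that $h_j\to h$ uniformly on $\oD$, $\Phi_j\to\Phi$ locally uniformly, and $F_j\to F$, $f_j\to f$ smoothly on compact subsets of $\Omega$.

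Then $h\circ f$ is the identity. So $f$ is an injective solution of a Beltrami equation with smooth coefficient, and hence a diffeomorphism onto an open set $U\subset\ID$. If $h(w)\in\Omega$, then $w=f_j(h_j(w))\to f(h(w))$. Thus $U=h^{-1}(\Omega)$, and $h_j\to h$ smoothly on compact subsets of $U$. Put
\[ \Sigma=\ID\setminus U . \]
If $\Sigma$ is empty, then $f$ is an $\infty$-solution.

The sets $h_j(\Sigma)$ approach $\partial\Omega$ from inside, so their areas tend to $0$. The $\IK_{f_j}$ are uniformly integrable, as $\A$ is superlinear. Therefore $\int_\Sigma|Dh_j|^2\to0$, and
\begin{equation}\label{Dh0}
Dh=0\quad\mbox{almost everywhere on }\Sigma .
\end{equation}
If $\Phi\equiv0$, it follows that $h$ is holomorphic, hence open, and $\Sigma$ is empty. We now suppose $\Phi\not\equiv0$.

\begin{lemma}\label{tip}
If $w_0\in\Sigma$, then at least two of the vertical prongs of $\Phi$ at $w_0$ have an initial segment in $\Sigma$.
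\end{lemma}

\pf Let $k\ge0$ be the order of $\Phi$ at $w_0$, and let $\gamma_0,\dots,\gamma_{k+1}$ be the prongs. Suppose that each of $\gamma_1,\dots,\gamma_{k+1}$ contains points of $U$ arbitrarily near $w_0$. We show that $w_0\in U$.

Take a disk $B\Subset\ID$ about $w_0$ whose closure contains no other zero of $\Phi$. Unless we say otherwise, $u,P,Q,x,y,m$ refer to the $j$th solution, $j$ is large, and constants are independent of $j$.

Choose a smooth nondecreasing $\psi$ with $\psi(u)=0$ for $u\le0$ and $\psi(u)=1$ for $u\ge1$. Put
\[ \tilde P=\int_0^u\psi\,dP,\qquad\tilde Q=\int_0^u\psi\,dQ,\qquad d\nu=\psi'(u)(P_xu_x+Q_yu_y)\,dm . \]
Then $0\le\tilde P\le\tilde Q$ and $\nu\ge0$, and all three vanish near the zeros of $\Phi_j$. Since $s$ is bounded for $u\le1$, and $u_-\le a^2$,
\begin{equation}\label{neg}
|P-\tilde P|+|Q-\tilde Q|\le C(1+a^2).
\end{equation}

{\em Step 1: $\nu$ is bounded on compact subsets of $B$.} Let $0\le\xi\in C_0^\infty(B)$ equal $1$ near $w_0$. The $k$ zeros of $\Phi_j$ in $B$ lie where $\xi=1$. By (\ref{FPhi}), the winding number of $F_j\circ h_j$ about each zero equals its order. Apply Stokes' theorem to $\xi(1-\psi(u))\,d\arg F$ outside small disks about these zeros. By (\ref{argF}),
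\begin{align*}
\int\xi\,d\nu&=2\pi k+\int(1-\psi(u))(P_x\xi_x+Q_y\xi_y)\,dm\\
&=2\pi k-\int\big((P-\tilde P)\xi_{xx}+(Q-\tilde Q)\xi_{yy}\big)\,dm .
\end{align*}
On the support of $\nabla\xi$ the natural coordinates converge smoothly. So (\ref{neg}) and the bound on the Dirichlet integrals prove the claim.

{\em Step 2: $\int\tilde Q\,dm$ is bounded on a neighbourhood of $w_0$.} A neighbourhood of $w_0$ in $B$ is made of $k+2$ natural rectangles of the limit $\Phi$, glued along the prongs. Let $X$ be the horizontal $\Phi$-distance to the prongs. In this neighbourhood choose $p_i\in\gamma_i\setminus\{w_0\}$, with $p_i\in U$ for $i\ge1$. Let $3\varepsilon$ be the $\Phi$-length of $\gamma_0$ between $w_0$ and $p_0$. Take $\delta>0$ small, and let $R_i$ be the closed natural square of $\Phi$ with centre $p_i$ and side $6\delta$. We may assume $R_i\subset U$ for $i\ge1$. We work in the thin star $\{X<3\delta\}$ and construct three functions there.

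First, $0\le\xi\le1$ is a fixed smooth function. It equals $1$ on the part of the star between $w_0$ and the squares, falls to $0$ within each $R_i$, and vanishes beyond.

Next, choose a smooth nonincreasing $\chi_0$ which equals $1$ on $(-\infty,\delta]$, is positive exactly on $(-\infty,2\delta)$, and is convex on $[3\delta/2,\infty)$. Then $\chi_0''\ge-\kappa^2\chi_0$ for some $\kappa>0$. On each of the strips $\{\delta/2<X<3\delta\}$ choose the natural coordinate of $\Phi_j$ so that $x\to X$. Put $\chi=\chi_0(x)$ on these strips and $\chi=1$ on $\{X\le\delta/2\}$. Thus $\chi_y=0$ and $\chi_{xx}\ge-\kappa^2\chi$.

Finally, let $Y$ be the function in (T2) for $\Phi_j$ on $B$, with base point $p_0$. If $\delta$ is small, then $Y<\varepsilon$ on $R_0$. Also $Y>2\varepsilon$ on a fixed neighbourhood of $w_0$. To see this, follow the vertical arc of $\Phi_j$ from $p_0$ until it is close to $w_0$, and use (T1) and the triangle inequality.

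Now put $\eta=\chi\cdot\big(\cosh(\kappa(Y-\varepsilon)_+)-1\big)$. These functions are uniformly Lipschitz and vanish on $R_0$. By (T2), off the zeros of $\Phi_j$ and in the sense of distributions,
\[ \eta_{xx}\ge-\kappa^2\eta,\qquad\eta_{yy}\ge\kappa^2\big(\eta+\chi\,1_{\{Y>\varepsilon\}}\big). \]
Test (\ref{scalar}) with $\xi\eta\,\psi(u)$ to get
\[ \int\xi\eta\,d\nu=-\int\big(\tilde P_x(\xi\eta)_x+\tilde Q_y(\xi\eta)_y\big)\,dm . \]
The terms involving $\nabla\xi$ are supported in $R_1\cup\dots\cup R_{k+1}$. There the solutions converge smoothly, so these terms are bounded. Integrating by parts and using $0\le\tilde P\le\tilde Q$, we find
\[ \int\xi\eta\,d\nu\ge\kappa^2\int\xi\big((\tilde Q-\tilde P)\eta+\tilde Q\chi\,1_{\{Y>\varepsilon\}}\big)\,dm-C\ge\kappa^2\int_{Y>\varepsilon}\xi\chi\,\tilde Q\,dm-C . \]
Step 1 now gives the claim.

{\em Step 3: $u$ is bounded above near each point $w\ne w_0$ of that neighbourhood.} Let $B_r\subset B_{2r}\subset B_{3r}$ be small disks about $w$ in the natural coordinate, with $r$ fixed. As $Q_+\le\tilde Q+C$, we have $\int_{B_{3r}}Q_+\,dm\le C$. Let $M=\sup_{B_r}u$, which we may suppose is positive, and put
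\[ N(u)=\int_0^{u_+}Q\,dP\le Q_+^2,\qquad N_M=N(\min\{u,M\}). \]
Let $0\le\xi\in C_0^\infty(B_{3r})$ equal $1$ on $B_{2r}$, and test (\ref{scalar}) with $\xi N_M$. The primitives $P^*=\int_0^uN_M\,dP$ and $Q^*=\int_0^uN_M\,dQ$ lie between $0$ and $N(M)Q_+$. Since $dP\le dQ$,
\[ \int_{0<u<M}\xi\,Q|\nabla P|^2\,dm\le\int(P^*\xi_{xx}+Q^*\xi_{yy})\,dm\le CN(M). \]
The Cauchy--Schwarz inequality gives $\int_{B_{2r}}|\nabla N_M|\,dm\le C\sqrt{N(M)}$.

So there is a circle between $\partial B_r$ and $\partial B_{2r}$ on which $N_M$ oscillates by at most $C\sqrt{N(M)}$ and $\min Q_+\le C$. By the maximum principle $N_M$ takes the value $N(M)$ on this circle. Hence $N(M)\le C+C\sqrt{N(M)}$, and $N(M)$ is bounded.

For $u\ge0$ let $W=e^{-s}Q$. By (\ref{PQ}),
\[ dW=du-W\,ds,\qquad dN=W(du+2\,ds). \]
Thus $W\,dW\le dN$ and $du\le dW+\frac12dN$. Therefore $M\le\sqrt{2N(M)}+\frac12N(M)$, which is bounded.

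{\em Conclusion.} By Step 3, $u$ is uniformly bounded above on a small circle about $w_0$, and so also inside it. There the $h_j$ are uniformly quasiconformal, and $|Dh_j|^2\ge e^{-u}|\Phi_j|\ge c|\Phi_j|$. Their limit is therefore not constant, and so is open. Thus $h(w_0)$ is an interior point of $\overline\Omega$, that is, $w_0\in U$. \qed

\begin{lemma}\label{holes}
Each point of $\Sigma$ lies on a vertical path $\gamma\subset\Sigma$ which cuts $\ID$ into two domains. One of them, $D$, is contained in $\Sigma$, and $h$ is constant on $\overline D$. In particular $h(\Sigma)$ is countable.
\end{lemma}

\pf The set $\Sigma$ is relatively closed. So Lemma \ref{tip} allows us to continue a vertical path through the given point as far as possible in both directions, staying in $\Sigma$. By (T1) this path separates $\ID$ into two domains, each having it as relative boundary. The connected set $U$ lies in one of them, and $h$ is constant on the other by (\ref{Dh0}). Each value in $h(\Sigma)$ is thus taken on an open set, so there are only countably many. \qed

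\section{Diffeomorphisms; proof of Theorem \ref{main1}.}

{\em Letting $L\to\infty$.} Fix $n$ and take the solutions of Lemma \ref{exist}. The functions $F$ are locally uniformly bounded, by the first case of Lemma \ref{interior}. The differentials are bounded in ${\cal Q}_n$, since $\int|\Phi|=\int|F|\le\int\lambda\IK_f$. So \S\ref{limits} applies. In the limit $\Phi\in{\cal Q}_n$, $h(w_i)=z_i$ for $i\le n$, and $h$ takes each side into the corresponding side.

Suppose $\Sigma\neq\emptyset$, and take $\gamma$ and $D$ from Lemma \ref{holes}. A trajectory free of zeros which meets $D$ cannot meet $\gamma$, so it lies in $D$. By (T3) we can choose one which joins two disjoint sides. These have disjoint images, yet $h$ is constant on $\overline D$. So $\Sigma$ is empty.

We have obtained an $\infty$-solution $f_n$, with inverse $h_n$ and $\Phi_n\in{\cal Q}_n$. Here $\lambda_n=\A'(\IK_{f_n})$. The function $\lambda_n\IK_{f_n}$ is integrable, being at most $C(1+|F_n|)$. By convexity and Lemma \ref{RS}, each $n$-admissible $g$ satisfies
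\begin{equation}\label{stab}
\E(g)-\E(f_n)\ge2\int_\Omega\lambda_ne^{-s_n}|\mu_g-\mu_{f_n}|^2+\frac12\int_V|\Phi_n|-\int_{g^{-1}(V)}\lambda_n\IK_g .
\end{equation}

{\em Letting $n\to\infty$.} Taking $g=f_0$ and $V=\emptyset$ gives $\E(f_n)\le\E(f_0)$. By the second case of Lemma \ref{interior}, $F_n$ and $\lambda_n$ are locally uniformly bounded. This is the only use of (\ref{A2}). Next take $g=f_0$ and $V\subset\ID$ compact. Then $f_0^{-1}(V)$ is compact in $\Omega$, so (\ref{stab}) bounds $\int_V|\Phi_n|$. Hence the $\Phi_n$ are locally uniformly bounded, and \S\ref{limits} applies again.

Let $f,h,\Phi,\Sigma$ denote the limit objects along a subsequence. Since the $w_i$ are dense, $h=f_0^{-1}$ on $\IS$. By Fatou's lemma,
\begin{equation}\label{lsc}
\E(f)\le\liminf\E(f_n).
\end{equation}
Suppose $\Sigma\ne\emptyset$. Then $\Phi\not\equiv0$, the set $\Sigma$ has interior, and $h(\Sigma)$ is countable. If $\zeta\in\partial\Omega\setminus h(\Sigma)$, then $h^{-1}(\zeta)=\{f_0(\zeta)\}$, and so $f(z)\to f_0(\zeta)$ as $z\to\zeta$. Thus $f$ itself is $n$-admissible for every $n$. Use (\ref{stab}) with $g=f$ and $V=\Sigma$, noting that $f^{-1}(\Sigma)$ is empty:
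\[ \frac12\int_\Sigma|\Phi_n|\le\E(f)-\E(f_n). \]
By (\ref{lsc}) and Fatou's lemma, $\int_\Sigma|\Phi|=0$, a contradiction.

So $f$ is a smooth $\infty$-solution. Its inverse $h$ is a continuous bijection $\oD\to\overline\Omega$, and $f$ extends to a homeomorphism with the boundary values of $f_0$.

Finally, let $g$ be any competitor. From (\ref{stab}) with $V=\emptyset$, (\ref{lsc}) and Fatou's lemma,
\[ \E(g)\ge\E(f)+2\int_\Omega\A'(\IK_f)\,e^{-s}|\mu_g-\mu_f|^2 . \]
So $f$ is a minimiser. If $g$ is another, then $\mu_g=\mu_f$. By Weyl's lemma the map $g\circ h\in W^{1,1}_{loc}$ is holomorphic. It is the identity on $\IS$, and so $g=f$. \qed

\section{Uniqueness; proof of Theorem \ref{main2}.}

Now $f$ is the minimiser, $f_n$ are its approximations from the last section, and $h$ is the given map. A $W^{1,2}$ map of finite distortion satisfies Lusin's condition $N$ \cite{HK}. As $h$ has degree one, the area formula shows that almost every point of $\ID$ has exactly one preimage. So there is a measurable $\mu^*$ on $\ID$ with $\mu^*\circ h=-h_\wbar/\overline{h_w}$ almost everywhere on $\{J_h>0\}$. It plays the part of the Beltrami coefficient of $h^{-1}$. If $\IK^*$ is the corresponding distortion, then $\E^*(h)=\int_\ID\A(\IK^*)\,dz$.

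\subsection{The lower bound.}

Fix $n$. We show that $\E^*(h)\ge\E(f_n)$; the first assertion then follows from (\ref{lsc}). We may assume $\Phi_n\not\equiv0$. For $\rho<1$ put $\psi_\rho=f_n(\rho h)\in W^{1,2}(\ID)$. Let $x$ be the real part of a natural coordinate of $\Phi_n$, and let $T_\rho$ be the quantity $T$ formed from $f_n$ and the coefficient $\mu^*(z/\rho)$. For a matrix $A$ with positive determinant, $|A^{-1}e_2|=|A^te_1|/\det A$. Also $\nabla(x\circ f_n)=e_1/a$. Hence
\[ \int_\ID|\nabla(x\circ\psi_\rho)|^2\,dw=\int_{\rho\ID}|F_n|\,T_\rho\,dz . \]

Let $\gamma$ be a horizontal trajectory as in (T3). As $\rho\to1$, the ends of $\psi_\rho(\gamma)$ approach the sides joined by $\gamma$. So $\liminf\int_\gamma|d(x\circ\psi_\rho)|$ is at least the length of $\gamma$. Integrate over $\gamma$, and use Fatou's lemma and $t^2\ge2t-1$. This gives
\[ \liminf_{\rho\to1}\int_{\rho\ID}|F_n|\,T_\rho\,dz\ge\int_\ID|\Phi_n|\,dw=\int_\ID|F_n|\,dz . \]
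By convexity and (\ref{point}),
\[ \rho^2\E^*(h)\ge\int_{\rho\ID}\A(\IK_{f_n})+\int_{\rho\ID}|F_n|(T_\rho-1). \]
Letting $\rho\to1$ proves the claim.

\subsection{Solutions of the Ahlfors--Hopf equation.}

Suppose that $h$ solves (\ref{AH}) with $\Phi\in L^1(\ID)$. If $\Phi\equiv0$, then $h$ is conformal and the result is clear. Otherwise $J_h>0$ almost everywhere, and the open set $U=h^{-1}(\ID)$ has full measure. Put $\lambda=\A'(\IK^*)$ and $\cosh s=\IK^*$. Then $\lambda\IK^*\in L^1(\ID)$, and so $\E^*(h)<\infty$. Form $T_\rho,\ell_\rho,\J_\rho$ from $h$, $\Phi$ and $\phi_\rho=f(\rho h)$. Since almost every point has at most one preimage, $\int\J_\rho\,dm\le m(\ID)$. We claim that
\begin{equation}\label{ell}
\liminf_{\rho\to1}\int\ell_\rho\,dm\ge m(\ID).
\end{equation}

As $|\Phi|$ and $|\Phi|^{1/2}$ are integrable, almost every vertical trajectory $\gamma$ has finite $\Phi$-length and finite Euclidean length. It therefore has endpoints on $\IS$. About each endpoint there are circular crosscuts of arbitrarily small radius and arbitrarily small $\Phi$-length, again because $\Phi\in L^1$. By (T1) the endpoints are distinct. On $\IS$ the maps $\phi_\rho$ tend to the identity. So for $\rho$ near $1$ both $\gamma$ and $\phi_\rho(\gamma)$ join two such crosscuts. By (T1), the lower limit of the lengths of $\phi_\rho(\gamma)$ is at least the length of $\gamma$. Fatou's lemma gives (\ref{ell}).

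Now $T-1=(\sqrt T-\sqrt\J)^2+2(\ell-1)+(1-\J)$. So convexity, (\ref{point}) and (\ref{ell}) give
\[ \frac{\E(f)}{\rho^2}-\E^*(h)\ge\int\big(\sqrt{T_\rho}-\sqrt{\J_\rho}\big)^2dm+2\int\lambda e^{-s}|\mu_f(\rho z)-\mu^*|^2dz-o(1). \]
The left side has a nonpositive limit, by the first assertion. Hence $\mu^*=\mu_f$, and the map $\phi=f\circ h$ satisfies $\J=T=1$ almost everywhere in $U$.

Thus $\phi:U\to\ID$ is holomorphic and onto, with multiplicity one almost everywhere. It is therefore conformal. Its inverse $\chi:\ID\to U$ satisfies $m(\chi(B))=m(B)$ for all disks $B\Subset\ID$. If $\chi$ were not an automorphism of $\ID$, its iterates would converge locally uniformly to a constant, by the Denjoy--Wolff theorem. Then $m(\chi^k(B))\to0$, which is impossible. So $U=\ID$. Since $\phi$ is the identity on $\IS$, we have $h=f^{-1}$. \qed

\section{A counterexample; proof of Theorem \ref{main3}.}

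We define $\A$ by $\A(1)=1$ and $\A'=\beta(\A)$, where $\beta$ is smooth and increasing and $\beta(x)\ge2x$. Then $\A$ is convex and $\A(t)\ge e^{2(t-1)}$. The function $\beta$ is built inductively, together with quasiconformal self-maps $h^n=(f^n)^{-1}$ of $\ID$ which fix $0$ and $1$. We start with $h^0$ the identity, $\beta(1)=R_0=2$ and $\varepsilon_0=1$.

We use a classical entire function ${\cal E}$; see \cite[\S4.1]{Ha}. It is bounded outside the half-strip $S=\{\Re\zeta>0,\ |\Im\zeta|<\pi\}$, and ${\cal E}(\zeta)-\exp\exp\zeta$ is bounded in $S$. Put $p_n=e^{i/n}/(n+1)$ and $B_n=B(p_n,|p_n|)$.

\subsection{The inductive step.}

At the start of step $n$, $\beta$ is defined on an initial interval and ends with the value $R_{n-1}$. Extend it provisionally to $[1,\infty)$ so that on the new part $2x\le\beta(x)\le2R_{n-1}+2x^2$, and
\[ n+1<\tau:=1+\int_1^\infty\frac{dx}{\beta(x)}<\infty . \]
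Linear growth on a long interval, followed by quadratic growth, achieves this. For large $X$ the number $t_n=1+\int_1^Xdx/\beta$ lies in $(n+1,\tau)$, and $\A(t_n)=X$. For small $\delta>0$ set
\[ \theta=\delta/X,\qquad \zeta=e^{-i/n}(w-p_n)/\theta,\qquad \Phi(w)={\cal E}(\zeta),\qquad C_n=\{w\in\ID:\zeta\in S\}. \]
For small $\theta$ the closure of the channel $C_n$ misses the closures of the earlier channels and the rays through the later points $p_k$. Let $h^n$ have the same Beltrami coefficient as $h^{n-1}$ off $C_n$. On $C_n$ let it have distortion $t_n$, with coefficient a positive multiple of $\overline\Phi$. Below, constants $c$ may depend on $n$, $\tau$ and the earlier steps, but not on $\delta$ or $X$.

The map $\chi=h^n\circ f^{n-1}$ has distortion at most $\tau$. It is conformal off $h^{n-1}(C_n)$, a set of area at most $c\theta$ which stays away from $0$. After reflection in $\IS$, it is an affine normalisation of a principal solution $\chi_0$ of a Beltrami equation. The $L^2$ isometry of the Beurling transform gives $\|D\chi_0-I\|_2\le c\sqrt\theta$. Hence $|h^n(C_n)|\le c\theta$, and $\chi$ tends to the identity uniformly and in $W^{1,2}(\ID)$ as $\theta\to0$. It follows that
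\[ \E(f^n)\le\E(f^{n-1})+c\delta+o(1)\qquad(X\to\infty). \]
Also $f^n\to f^{n-1}$ and $h^n\to h^{n-1}$ uniformly. Since $\|Df^n\|_2^2=2\int\IK_{h^n}\to\|Df^{n-1}\|_2^2$, we have $Df^n\to Df^{n-1}$ in $L^2$.

Fix $\delta$ with $c\delta<2^{-n-1}$, and put $R_n=\exp\exp(2X/\delta)$. For all large $X$,
\begin{equation}\label{close}
\begin{gathered}
\E(f^n)\le\E(f^{n-1})+2^{-n},\qquad \log\log R_n\le\omega(X)-1,\\
\|f^n-f^{n-1}\|_\infty+\|h^n-h^{n-1}\|_\infty+\|Df^n-Df^{n-1}\|_2\le2^{-n}\varepsilon_{n-1}.
\end{gathered}
\end{equation}
We keep $\beta$ on $[1,X]$ and raise it smoothly to the value $R_n$ on $[X,X+1/R_n]$. However $\beta$ is continued afterwards, we then have
\begin{equation}\label{steep}
(t-t_n)_+\le(\A(t)+1)/R_n .
\end{equation}

\begin{lemma}\label{forced}
If $X$ is large enough, there is $\varepsilon_n\in(0,\varepsilon_{n-1})$ with the following property, for every continuation of $\beta$. No homeomorphism $g:\oD\to\oD$ of finite distortion satisfies all of
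\[ \E(g)\le n,\qquad |g-f^n|\le\varepsilon_n\ \mbox{on }\IS,\qquad \IK_g\le n\ \mbox{almost everywhere on }h^n(B_n). \]
\end{lemma}

\pf Suppose $g$ is such a map. The norms of $\IK_g$ in every $L^r$, $r<\infty$, are bounded in terms of $n$ and $r$. So $g\in W^{1,r}(\ID)$ for all $r<2$. By higher integrability for quasiconformal maps, $\|J_{f^n}\|_q\le c$ for some $q>1$ depending on $\tau$. In particular $\phi=g\circ h^n\in W^{1,1}(\ID)$.

The map $\phi$ moves points of $\IS$ by at most $\varepsilon_n$. The function $\Phi$ is entire, and its vertical trajectories in $\ID$ have finite total transverse measure. By (T1), $\int\ell\,dm\ge m(\ID)-\frac12$ once $\varepsilon_n$ is small in terms of $\Phi$. With $T=|\phi_y|^2/J_\phi$ and $2\ell\le T+\J$, this gives
\[ \int_\ID(T-1)|\Phi|\,dw\ge-1 . \]

Off $C_n$ we have $|\Phi|\le c$ and $T\le c\,\IK_g(h^n)$. So this region contributes at most $c\int\IK_gJ_{f^n}\le c$. On $C_n$ the vertical direction is the direction of least stretch of $h^n$. Hence
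\[ T\le\exp\big(\operatorname{arccosh}\IK_g(h^n)-\operatorname{arccosh}t_n\big)\quad\mbox{on }C_n. \]
Thus $T-1\le c(\IK_g(h^n)-t_n)_+$ on $C_n$, and $T-1\le-1/c$ on $C_n\cap B_n$. Consequently
\[ \int_{C_n\cap B_n}|\Phi|\,dw\le c+c\,\sup_\ID|\Phi|\int_\ID(\IK_g-t_n)_+J_{f^n}\,dz . \]
By (\ref{steep}), $\|(\IK_g-t_n)_+\|_1\le c/R_n$. H\"older's inequality and interpolation then bound the last integral by $cR_n^{-1/c}$. Also $\sup_\ID|\Phi|\le c\exp\exp(X/\delta)$. So the right side stays bounded as $X\to\infty$. The left side tends to infinity, because $|\Phi|\ge\exp(\frac12e^{\Re\zeta})-c$ where $\Re\zeta>0$ and $|\Im\zeta|<1$. This is a contradiction for large $X$. \qed

Fixing such $X$ and $\varepsilon_n$ completes step $n$.

\subsection{The limit.}

Since $t_n\to\infty$, the function $\A$ is finite on $[1,\infty)$ and satisfies (\ref{A1}). The upper bounds on $\beta$ and $R_n$ give $\log\log\beta(x)\le\omega(x)$ for large $x$.

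By (\ref{close}), the maps $f^n$ and their inverses converge uniformly, and $f^n$ converges in $W^{1,2}$. So the limit $f_0$ of the $f^n$ is a homeomorphism of $\oD$, with $\|f_0-f^n\|_\infty\le\varepsilon_n$. By Fatou's lemma it has finite distortion and finite energy.

The sets $h^n(B_n)$ shrink to $0$. If $g$ had finite energy, the boundary values of $f_0$, and bounded distortion near $0$, it would contradict Lemma \ref{forced} for large $n$. In particular no competitor of finite energy is a diffeomorphism of $\ID$. \qed

\end{document}
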